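\documentclass{article}
\usepackage{amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\Real}{\mathbb R}
\newcommand{\Torus}{\mathbb T}

\begin{document}

\title{Non-Existence of Admissible Weak Solutions in $L^p$\\ for the Incompressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in three dimensions the existence theory for admissible weak solutions of the incompressible Euler equations does not extend from $L^2$ to any $L^p$ with $p>2$. For every $\alpha<1/2$ there are initial data in $L^2\cap C^\alpha(\Real^3)$ without a bounded admissible solution, even for short time. For every $q<4$ there are data in $L^2\cap L^q(\Real^3)$ without an admissible solution in $L^3_{loc}$, and hence without one that satisfies the local energy inequality. For all these data the admissible solution is unique and conserves energy. The proof uses a result of K. Choi (\cite{choi}) on Hill's vortex.
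\end{abstract}

\section{Introduction}
Let $L^2_\sigma$ denote the space of solenoidal $L^2$-vectorfields on $\Real^3$ or on the torus $\Torus^d$, and consider the incompressible Euler equations
\begin{equation}
\begin{aligned}
\partial_tv+\operatorname{div}(v\otimes v)+\nabla\mathsf p&=0\\
\operatorname{div}v&=0.
\end{aligned}
\end{equation}
By a \emph{weak solution} on $[0,T]$ with initial data $v_0$ we mean a weakly continuous map $v:[0,T]\to L^2_\sigma$ with $v(0)=v_0$ which solves these equations in the sense of distributions. It is \emph{admissible} if $\norm{v(t)}_2\leq\norm{v_0}_2$ for all $t$. A stronger criterion (\cite{dr,euler2}) asks in addition for the \emph{local energy inequality}
\begin{equation}\label{local}
v\in L^3_{loc},\qquad\partial_t\frac{|v|^2}{2}+\operatorname{div}\left(\Big(\frac{|v|^2}{2}+\mathsf p\Big)v\right)\leq0\qquad\text{for }0<t<T.
\end{equation}

E. Wiedemann \cite{wied} constructed weak solutions for all $v_0\in L^2_\sigma(\Torus^d)$. They are not admissible, but they stay in $L^p$ if $v_0\in L^p$ and $2\leq p<\infty$, since only the Poisson semigroup and Riesz transforms enter the subsolution. J. Demmel and E. Wiedemann \cite{dw} have recently obtained admissible solutions for all data. They leave (\ref{local}) open and point out that $L^2$ data cannot be expected to produce the necessary integrability. One may still hope that data in $L^3$ have solutions satisfying (\ref{local}), or that bounded data have bounded admissible solutions. In this paper we show that both statements are false.

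In cylindrical coordinates, let $u[\xi]$ be the Biot--Savart velocity of the vorticity $r\xi e_\theta$, where $\xi=\xi(r,z)$, and put
\begin{equation}
\mathcal D=\{u[\xi]:\ \xi\in C_c^\infty(\Real^3)\text{ axisymmetric}\}.
\end{equation}
We write $X_q$ for the closure of $\mathcal D$ in $L^2\cap L^q$, and $X^\alpha$ for its closure in $L^2\cap C^\alpha$. Here $C^0$ carries the supremum norm.

\begin{thm}\label{main}
Let $X=X_q$ with $2\leq q<\infty$, or $X=X^\alpha$ with $0\leq\alpha<1/2$. For every $v_0$ in a residual subset of $X$ there is a weak solution $v\in C([0,\infty);L^2(\Real^3))$ with data $v_0$ and constant energy. Every admissible weak solution with data $v_0$, symmetric or not, coincides with $v$. Moreover,
\begin{equation}\label{infinite}
\int_I\norm{v(t)}_{L^p(B)}dt=\infty
\end{equation}
in each of the following cases:
\begin{enumerate}
\item[(A)] $X=X_q$, $\frac{6q}{q+4}<p\leq\infty$, $I\subset(0,\infty)$ is any non-empty open interval, and $B$ is any ball centred on the symmetry axis;
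\item[(B)] $X=X^\alpha$, $\frac{6}{1-2\alpha}<p\leq\infty$, $I=(0,t_0)$ with any $t_0>0$, and $B$ is as in (A);
\item[(C)] $X$ and $p$ are as in (B), $I$ is as in (A), and $B=\Real^3$.
\end{enumerate}
\end{thm}

Note that $\frac{6q}{q+4}<q$ whenever $q>2$, and that $\frac{6q}{q+4}<3$ whenever $q<4$. So for $q<4$ these data have no admissible solution satisfying (\ref{local}) on any time interval. Case (B) includes data above the Onsager exponent $1/3$. On the torus we obtain

\begin{thm}\label{torus}
Let $d\geq3$ and $2<p\leq\infty$. There exists a solenoidal $v_0\in L^p(\Torus^d)$, continuous if $p=\infty$, such that for no $T>0$ is there an admissible weak solution in $L^\infty((0,T);L^p)$ with data $v_0$. For $d=3$ such data are residual.
\end{thm}

Norm inflation for Euler in $H^s$, $0<s<5/2$, is due to X. Luo \cite{luo}, who also raised the question of inflation in $L^p$ for Navier--Stokes (\cite{luo2}). The work closest to ours is that of Q. Chen and Y. Xie \cite{cx} on this question. They obtain arbitrarily large growth of the $L^p$ norm in Euler flows from the radial expansion of a thin vortex ring, and we rely on the same effect. Theorem \ref{main} needs more than a large growth factor: the growth has to be a power of the length scale, survive integration in time, and occur near every element of $\mathcal D$.

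To achieve this we put a ring of radius $\delta$ at the front stagnation point of a small Hill vortex. By orbital stability the strain at this point persists for the time $O(\log\frac1\delta)$ which the ring needs to reach almost unit size. Its core then becomes thinner, and its velocity larger, by a factor of almost $\delta^{-1/2}$. The difficulty is to show that the strain does not spread the core in the meantime. We measure concentration by the energy, as in \cite{bcm,gjz}, and use a virial identity to show that the anisotropy of the core averages out in time. The passage from smooth solutions to generic uniqueness follows \cite{lmp,galeati}.

We do not claim that the exponents in Theorem \ref{main} are optimal. In particular, we do not know whether (\ref{local}) can be satisfied for all bounded data, or whether (B) extends to $1/2\leq\alpha<1$. Our method says nothing about $d=2$.

\section{Preliminaries}
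If $v$ is admissible and $u$ is a \emph{smooth} solution, i.e. $u\in C^1([0,T];H^m)$ for all $m$, then the weak-strong stability estimate
\begin{equation}\label{ws}
\norm{v(t)-u(t)}_2\leq\norm{v(0)-u(0)}_2\exp\int_0^t\norm{\nabla u}_\infty ds
\end{equation}
holds (cf. \cite{bds}). Data in $\mathcal D$ have global smooth solutions $u=u[\xi]$, and these satisfy $\partial_t\xi+u\cdot\nabla\xi=0$ (\cite{uy,mb}).

Lebesgue norms refer to $\Real^3$, but we often regard axisymmetric objects as functions of $x=(r,z)$ in the half plane $r>0$. To $\xi$ we associate the measure $\omega=r\xi\,drdz$. With $\nabla^\perp=(-\partial_z,\partial_r)$ we have $u[\xi]=r^{-1}\nabla^\perp\psi$, where
\begin{equation}
\psi(x)=\frac1{2\pi}\int G(x,x')d\omega(x'),\qquad G=\sqrt{rr'}F(s),\qquad s=\frac{|x-x'|^2}{rr'}.
\end{equation}
We use the following standard facts (see \cite{fs} and \cite[Section 2]{choi}). The function $F$ is smooth, positive and decreasing. As $s\to0$, $F(s)=-\frac12\log s+O(1)$ and $sF'(s)=-\frac12+O(\sqrt s)$. As $s\to\infty$, $F(s)\sim\frac\pi2s^{-3/2}$ and $sF'(s)=O(s^{-3/2})$. Writing $\underline r=\min\{r,r'\}$, it follows that
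\begin{equation}\label{kernel}
s|F'|\lesssim F\lesssim s^{-1/4},\qquad\sqrt{rr'}s|F'|\lesssim\underline r,\qquad G\lesssim\underline r\Big(1+\log_+\frac{\underline r}{|x-x'|}\Big).
\end{equation}
Furthermore (\cite{fs}),
\begin{equation}\label{sup}
\norm{u[\xi]}_\infty\lesssim\norm{r^2\xi}_1^{1/4}\norm{\xi}_1^{1/4}\norm{\xi}_\infty^{1/2}.
\end{equation}

The energy and the impulse are given, up to constant factors, by
\begin{equation}
H(\omega)=\iint G\,d\omega d\omega=\norm{u[\xi]}_2^2,\qquad P(\omega)=\int r^2d\omega.
\end{equation}
For a vectorfield $V=(V_r,V_z)$ put
\begin{equation}
\sigma_V=\frac{V_r}{r},\qquad\kappa_V(x,x')=\frac{(V(x)-V(x'))\cdot(x-x')}{|x-x'|^2},
\end{equation}
and $a_V=(V(x)\cdot\nabla_x+V(x')\cdot\nabla_{x'})G$. With $\bar\sigma=\frac12(\sigma_V(x)+\sigma_V(x'))$ one computes
\begin{equation}\label{av}
a_V=\bar\sigma G+2\sqrt{rr'}sF'(s)(\kappa_V-\bar\sigma),\qquad\text{so that}\qquad|a_V|\lesssim(|\bar\sigma|+|\kappa_V|)G.
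\end{equation}
Let $A(V;\omega)=\iint a_V\,d\omega d\omega=4\pi\int V\cdot\nabla\psi\,d\omega$. If $\xi$ is transported by $u[\xi]+V$, where $V$ is solenoidal in $\Real^3$, then
\begin{equation}\label{ident}
\begin{gathered}
\frac{d}{dt}H(\omega)=A(V;\omega),\qquad\frac{d}{dt}P(\omega)=2\int\sigma_Vr^2d\omega,\\
\frac{d}{dt}\int\Psi\,d\omega=\int(\partial_t+V\cdot\nabla)\Psi\,d\omega-\frac1{4\pi}A(r^{-1}\nabla^\perp\Psi;\omega)
\end{gathered}
\end{equation}
for smooth $\Psi$. Indeed, $u[\xi]\cdot\nabla\Psi=-r^{-1}\nabla^\perp\Psi\cdot\nabla\psi$, which vanishes for $\Psi=\psi$, and $a_V=0$ for a constant vertical $V$.

In what follows $\beta$ denotes the angle between $x-x'$ and the $r$-axis.

\begin{lem}\label{velocity}
Let $\xi$ be axisymmetric, bounded and compactly supported. Put $V=u[\xi]$, $N(\xi)=\norm{\xi}_1^{1/3}\norm{\xi}_\infty^{2/3}$ and $\mathcal L=\log(2+|x-x'|^{-1})$. Then $|\sigma_V|\lesssim N(\xi)$ and
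\begin{equation}\label{quot}
\frac{|V(x)-V(x')|}{|x-x'|}\lesssim N(\xi)+\underline r\min\left\{\norm{\xi}_6|x-x'|^{-1/2},\ (\norm{\xi}_6+\norm{\xi}_\infty)\mathcal L\right\}.
\end{equation}
Suppose that $\norm{\xi}_6+\norm{\xi}_\infty\lesssim1$, let $x_0=(0,Z)$ and $S=\sigma_V(x_0)$. Then, for $x,x'$ within distance $\rho\leq1$ of $x_0$,
\begin{equation}\label{linear}
\begin{gathered}
\sigma_V=S+O(\rho^{1/2}),\qquad\kappa_V=\frac S2(3\cos2\beta-1)+O(\rho^{1/2}\mathcal L),\\
V_z(x)-V_z(x_0)=-2S(z-Z)+O(\rho^{3/2}).
\end{gathered}
\end{equation}
\end{lem}

\begin{proof}
We work in $\Real^3$. Let $Jx=re_\theta$ and $K=\nabla\frac1{4\pi|x|}$. Then
\begin{equation}
V(x)=\int K(x-y)\times Jy\,\xi(y)dy=f(x)\times Jx+\tilde V(x),
\end{equation}
where $f=K*\xi$ and $\tilde V=-(K\times J)*\xi$. Both $f$ and $\nabla\tilde V$ are convolutions of $\xi$ with smooth kernels homogeneous of degree $-2$. They are therefore bounded by $CN(\xi)$, $\frac12$-H\"older continuous with constant $C\norm{\xi}_6$, and log-Lipschitz with constant $C(\norm{\xi}_6+\norm{\xi}_\infty)$. All claims now follow from $\sigma_V=-f_z+e_\theta\cdot\nabla\tilde Ve_\theta$, from
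\begin{equation}
V(x)-V(x')=\tilde V(x)-\tilde V(x')+f(x)\times J(x-x')+(f(x)-f(x'))\times Jx',
\end{equation}
and from $\nabla V(x_0)=\operatorname{diag}(S,S,-2S)$, which holds by symmetry and incompressibility.
\end{proof}

Finally, \emph{Hill's vortex} $\xi^H$ is the indicator function of the unit ball. It travels in the $z$-direction with speed $W=2/15$. The stream function of $u^H=u[\xi^H]$ is $\frac{r^2}{15}+\frac{r^2}{10}(1-|x|^2)$ inside the ball and $\frac{r^2}{15}|x|^{-3}$ outside. Hence
\begin{equation}\label{hill}
\max\sigma_{u^H}=\sigma_{u^H}(0,1)=\frac15,\qquad u^H_z\leq\frac W8\quad\text{for }z\geq2,
\end{equation}
and $Y=1$ is an attracting equilibrium of $Y'=u_z^H(0,Y)-W$. The next statement is contained in Theorems 3.1 and 3.2 of \cite{choi}. The convergence without the weight $r^2$ follows from that of the masses.

\begin{thm}\label{compact}
Let $\xi_n$ be axisymmetric and compactly supported, with $0\leq\xi_n\leq1$ and $|\{0<\xi_n<1\}|\to0$. If the $L^1$ norm, the impulse and the energy of $\xi_n$ converge to those of $\xi^H$, then
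\begin{equation}
\inf_{\tau\in\Real}\norm{(1+r^2)(\xi_n(\cdot+\tau e_z)-\xi^H)}_1\to0.
\end{equation}
\end{thm}

\section{Proof of Theorem \ref{main}}
Everything reduces to a statement about smooth solutions.

\begin{prop}\label{inflation}
Let $X$, $p$, $I$, $B$ be as in (A), (B) or (C), with $I$ bounded, and let $u_0\in\mathcal D$. Then there are $u_0^\delta\in\mathcal D$ with $u_0^\delta\to u_0$ in $X$ as $\delta\to0$, whose solutions satisfy $\int_I\norm{u^\delta}_{L^p(B)}dt\to\infty$.
\end{prop}

Let us first deduce the theorem. By (\ref{ws}), each $u_0\in\mathcal D$ has an open neighbourhood in $X$ such that all admissible solutions starting there stay within $L^2$-distance $1/j$ of $u$ up to time $j$. The union $\mathcal U_j$ of these neighbourhoods is open and dense. If $v_0\in\bigcap_j\mathcal U_j$, then any two admissible solutions with data $v_0$ agree. Also, smooth solutions whose data converge to $v_0$ in $X$ form a Cauchy sequence in $C([0,j];L^2)$ for every $j$. Their limit is a weak solution with constant energy.

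The integral in (\ref{infinite}) is lower semicontinuous on $C(\bar I;L^2)$. By Proposition \ref{inflation} and (\ref{ws}), it thus exceeds $j$ for all admissible solutions with data in an open dense set. We intersect these sets over $j$, over countably many $I$ and $B$, and over a sequence of exponents $p$ decreasing to the threshold. The other exponents follow by interpolation with $L^2$. It remains to prove the proposition.

\subsection*{The initial data}
Fix $g>1$ and $\theta>1$ such that
\begin{equation}\label{expo1}
g<2\theta,\qquad g<\Big(\theta+\frac12\Big)\Big(1-\frac2p\Big),
\end{equation}
and
\begin{equation}\label{expo2}
g>\theta\Big(1-\frac2q\Big)-\frac1q\quad\text{if }X=X_q,\qquad g>2\theta-\frac{(1+2\theta)(1-\alpha)}3\quad\text{if }X=X^\alpha.
\end{equation}
The assumptions on $p$ make this possible. For $X_q$, take $g$ close to $1$ and $\theta$ slightly below $\frac{q+1}{q-2}$ (large, if $q=2$). For $X^\alpha$, take $1+\alpha<g<\frac32(1-\frac2p)$ and $\theta$ close to $1$. Next fix $0<\eta<\frac1{10}$ such that $4\eta$ is smaller than $g-1$, $\theta-1$ and the two gaps in (\ref{expo1}), and such that $[(1-2\eta)t_*,t_*]\subset I$ for some $t_*$. Put
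\begin{equation}
L=\log\frac1\delta,\qquad\gamma=\delta^g,\qquad a_0=\delta^\theta,\qquad T=5(1-\eta)L.
\end{equation}
Constants may depend on everything except $\delta$. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in time, and $O(\delta^+)$ means $O(\delta^c)$ for some $c>0$.

We seek the solution in the form
\begin{equation}\label{scale}
u^\delta(x,t)=Uu\Big(\frac{x-z_0e_z}{\ell},\Omega t\Big),\qquad U=\Omega\ell.
\end{equation}
If $z_Be_z$ is the centre of $B$ and $z^*=5W(1-\frac32\eta)L$, the parameters are
\begin{equation}
\begin{array}{llll}
\text{(A)}&\Omega=5L/t_*,&\ell=L^{1/q}/\Omega,&z_0=z_B-\ell z^*;\\
\text{(B)}&\Omega=L^2,&\ell=L^{-8},&z_0=z_B;\\
\text{(C)}&\Omega=5L/t_*,&\ell=L^{-8},&z_0=e^{1/\delta}.
\end{array}
\end{equation}
Thus in case (A) the perturbation starts far away and reaches $B$ at high speed. Unless stated otherwise, we work with the rescaled solution $u=u[\xi]$.

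Its initial value is given by $\xi_0=\xi_0^b+\xi_0^h+\xi_0^c$. The background $\xi_0^b$ corresponds to $u_0$ under (\ref{scale}). The Hill part $\xi_0^h$ is smooth and radial, with $0\leq\xi_0^h\leq\xi^H$ and $\xi_0^h=1$ for $|x|\leq1-\delta$. The ring is
\begin{equation}
\xi_0^c(x)=\frac{\gamma}{ra_0^2}\phi\Big(\frac{x-(\delta,1)}{a_0}\Big),
\end{equation}
where $\phi$ is a smooth probability density supported in the unit disc. We let each of the three parts be transported by $u$, and write $u^b,u^h,u^c$ for their velocities and $\omega^b,\omega^h,\omega^c$ for their measures. Then $\omega^c=\gamma\mu$ with a probability measure $\mu$, and at all times
\begin{equation}\label{density}
d\mu\lesssim\frac{r}{\delta a_0^2}drdz,\qquad N(\xi^b)\lesssim\frac1\Omega,\qquad\norm{\xi^b}_6+\norm{\xi^b}_\infty\lesssim\frac{\ell^{1/2}}{\Omega}.
\end{equation}
In particular $V:=u^b+u^h$ satisfies Lemma \ref{velocity} with uniform constants.

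At time zero we have
\begin{equation}\label{H0}
H(\mu)=\delta\Big(\log\frac{\delta}{a_0}+O(1)\Big),
\end{equation}
and $\norm{u^c}_\infty\lesssim\gamma/a_0$ by (\ref{sup}). Interpolation, and the inequalities of Morrey and Calder\'on--Zygmund for $\alpha>0$, give
\begin{equation}
\norm{u^c(0)}_q\lesssim\gamma(\delta L)^{\frac1q}a_0^{\frac2q-1},\qquad[u^c(0)]_{C^\alpha}\lesssim\gamma a_0^{-2}(\delta a_0^2)^{\frac{1-\alpha}3}.
\end{equation}
The second condition in (\ref{expo2}) implies $g>\theta$. So in all cases $\norm{u^c(0)}_X=O(\delta^+)$, and undoing the scaling changes this only by a power of $L$. In the original variables the Hill part has norm $\lesssim U\ell^{3/q}$ in $X_q$ and $\lesssim U\ell^{-\alpha}$ in $X^\alpha$, and these bounds tend to zero in the respective cases. Hence $u_0^\delta\to u_0$ in $X$.

Suppose for the moment that $P(\mu)\leq4$ up to some time $t\leq T$. Then $\norm{u^c}_\infty\leq\delta^{-C}$ by (\ref{sup}). As $|\sigma_V|\lesssim1$, the measure $\mu$ is supported in $\{r\leq\delta^{-C}\}$ and has density at most $\delta^{-C}$. With $\lambda=L+\log_+|x-x'|^{-1}$ we obtain, on the support of $\mu$,
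\begin{equation}\label{logs}
G\lesssim\underline r\lambda,\qquad\mathcal L\lesssim\lambda,\qquad\int\lambda^2d\mu(x')\lesssim L^2,\qquad H(\mu)\lesssim LP(\mu)^{1/2}.
\end{equation}

\subsection*{Persistence of the strain}
Define $Z'=V_z(0,Z,t)$ with $Z(0)=1$, and $S(t)=\sigma_V(0,Z(t),t)$.

\begin{lem}\label{ambient}
For small $\delta$ there is $T_1\in[5(1-2\eta)L+1,T]$ such that on $[0,T_1]$
\begin{equation}\label{strain}
S=\frac15+o(1),\qquad\sup_x\sigma_V\leq\frac15+o(1).
\end{equation}
For $t\in[T_1-1,T_1]$ we have $t/\Omega\in I$, and in cases (A) and (B) also $z_0+\ell Z(t)=z_B+o(1)$.
\end{lem}

\begin{proof}
Define the centre $\tau(t)$ by $\int_{\Real^3}\tanh(z-\tau)\xi^hdx=0$, so that $\tau(0)=0$, and let
\begin{equation}
e(t)=\norm{(1+r^2)(\xi^h(\cdot+\tau e_z)-\xi^H)}_1.
\end{equation}
In case (A) let $T_1$ be the first time at which $\tau=z^*$, or $T$ if that is smaller. Otherwise let $T_1=T$. Fix a small $\varepsilon>0$, and let $T_2\leq T_1$ be maximal with $e\leq\varepsilon$ on $[0,T_2]$. We work on this interval.

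By Lemma \ref{velocity} and (\ref{sup}), $\sigma_{u^h}$ and $u^h$ differ uniformly from the translates of $\sigma_{u^H}$ and $u^H$ by $O(e^{1/3})$ and $O(e^{1/2})$, respectively. If $\varepsilon$ is small, it follows that $\sigma_V\leq L/T$. So $P(\mu)\leq4$ by (\ref{ident}), and (\ref{logs}) yields
\begin{equation}\label{ringsmall}
\norm{u^c}_2=O(\delta^+).
\end{equation}
Differentiating the definition of $\tau$ gives $\int\tanh'(z-\tau)(u_z-\tau')\xi^hdx=0$. Hill's vortex satisfies the same identity with $\tau'=W$. Using (\ref{ringsmall}), and (\ref{quot}) with $x'=(0,\tau)$ for $u^b$, we find
\begin{equation}\label{speed}
\tau'=W+u^b_z(0,\tau)+O(e^{1/2})+o(1).
\end{equation}

Next consider the background in the original variables, in which the time interval is bounded. There it is transported by its own velocity plus a field whose $L^2$ norm is $\lesssim U\ell^{3/2}=o(1)$. The moment $M=\norm{r^2\xi^b}_1$ thus satisfies $M'\lesssim M+M^{1/2}$, and by (\ref{sup}) the background velocity is bounded by a constant $C_1$. Testing the equation for $|\xi^b|$ with an increasing cut-off function of $|x|-C_1t$ shows that its mass outside a fixed ball is $o(1)$. Returning to the rescaled variables, we have
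\begin{equation}\label{back}
\norm{u^b}_\infty\lesssim\frac1U,\qquad\xi^b=\xi_1+\xi_2,\qquad N(\xi_2)=o(1/\Omega),
\end{equation}
where $\xi_1$ is the part of $\xi^b$ inside that ball.

We claim that $H(\omega^h)$ and $P(\omega^h)$ vary by $o(1)$ on $[0,T_2]$. Their derivatives are given by (\ref{ident}) with the external field $u^b+u^c$. The contribution of $u^c$ to either derivative is $\lesssim(1+\norm{u^h}_\infty)\norm{u^c}_2\norm{r\xi^h}_2=O(\delta^+)$. To treat $u^b$, observe that (\ref{kernel}), the Hardy--Littlewood--Sobolev inequality in the plane and $0\leq\xi^h\leq1$ give
\begin{equation}
\iint\frac{\underline rG}{|x-x'|^{1/2}}d\omega^hd\omega^h\lesssim\iint\frac{(rr')^{5/4}}{|x-x'|}d\omega^hd\omega^h\lesssim\Big(\int r^3(\xi^h)^{4/3}drdz\Big)^{3/2}\lesssim1.
\end{equation}
By (\ref{av}) and (\ref{quot}), the contribution of any field $u[\tilde\xi]$ is therefore
\begin{equation}\label{contrib}
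\lesssim N(\tilde\xi)+\norm{\tilde\xi}_6.
\end{equation}
In case (B) this proves the claim, since $T/\Omega\to0$. In case (C) all velocities are at most $\delta^{-C}$, so the supports of $\xi^b$ and $\xi^h$ remain exponentially far apart. Then $\nabla u^b=o(1/L)$ on the convex hull of the latter, and the claim follows from (\ref{av}).

In case (A) we have $U\to\infty$, and by (\ref{back}) and (\ref{contrib}) only $u[\xi_1]$ needs attention. For small $\varepsilon$, (\ref{speed}) and (\ref{hill}) show that $\tau'\geq W/2\geq V_z$ on $\{z\geq\tau+2\}$. Testing with an increasing cut-off function of $z-\tau$ and using (\ref{ringsmall}), we see that the part $\xi^+$ of $\xi^h$ in $\{z\geq\tau+3\}$ has mass $O(\delta^+)$. Since $\norm{r^2\xi^+}_1\lesssim1$, H\"older's inequality gives
\begin{equation}\label{ahead}
\norm{r\xi^+}_1=O(\delta^+),\qquad\norm{u[\xi^+]}_2\lesssim\norm{r\xi^+}_{6/5}=O(\delta^+).
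\end{equation}
As long as $z_0+\ell(\tau+3)\leq-\sqrt U$, we have $\nabla u[\xi_1]=o(1/\Omega)$ on the half space $\{z\leq\tau+3\}$. By (\ref{ahead}), the terms involving $\xi^+$ contribute $\lesssim\norm{u[\xi_1]}_\infty\norm{r\xi^+}_1=O(\delta^+)$ to the derivative of $P$, and $\lesssim N(\xi_1)\norm{u[\xi^+]}_2+\norm{\xi_1}_6=o(1/\Omega)$ to that of $H$. As $T\lesssim\Omega$, these times contribute $o(1)$ in total. The remaining times form an interval of length $\lesssim\sqrt U/\ell$, because $\tau'\geq W/2$ and $z_0+\ell\tau\leq z_B$. By (\ref{contrib}) they contribute $\lesssim\sqrt U/(\ell\Omega)=U^{-1/2}$. The claim is proved.

Since $\xi^h(t)$ is a rearrangement of $\xi^h_0$, Theorem \ref{compact} applies along any sequence of times in $[0,T_2]$. By the definition of $\tau$, the translation it provides differs from $\tau$ by $o(1)$. Hence $e=o(1)$ on $[0,T_2]$, and so $T_2=T_1$. By (\ref{speed}) and (\ref{quot}), $Y=Z-\tau$ satisfies
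\begin{equation}
Y'=u^H_z(0,Y)-W+o(1)(1+|Y|),\qquad Y(0)=1.
\end{equation}
Therefore $Y=1+o(1)$, and (\ref{strain}) follows from (\ref{hill}).

In case (A), $\tau'=W+o(1)$. Thus $T_1=5(1-\frac32\eta+o(1))L$, and $Z=z^*+O(1)$ on $[T_1-1,T_1]$. In case (B), $\ell|Z-1|\lesssim(1+U)T/\Omega\to0$. The remaining assertions are clear from the choice of $\Omega$ and $z_0$.
\end{proof}

\subsection*{Concentration of the ring}
The expected radii of the ring and of its core are
\begin{equation}
R(t)=\delta\exp\int_0^tS\,ds=\delta^{1+o(1)}e^{t/5},\qquad a(t)=a_0\sqrt{\delta/R(t)}.
\end{equation}
Put $b=\delta^{-\eta}a$. By the choice of $\eta$ we have, on $[0,T_1]$,
\begin{equation}\label{sizes}
\delta\leq R\leq\delta^{\eta-o(1)},\qquad\frac bR=O(\delta^+),\qquad\frac{b^2}{\gamma}=O(\delta^+).
\end{equation}

\begin{lem}\label{core}
For small $\delta$ and every $t\in[0,T_1]$ there is a point $x_*=(r_*,z_*)$ with $R/2\leq r_*\leq2R$ and $z_*=Z+o(1)$, such that the disc of radius $b$ about $x_*$ has $\mu$-measure at least $1/2$.
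\end{lem}

\begin{proof}
We write $H=H(\mu)$ and $P=P(\mu)$. By (\ref{ident}), (\ref{strain}) and (\ref{logs}),
\begin{equation}\label{crude}
P\leq\delta^{-o(1)}R^2,\qquad H\leq\delta^{-o(1)}R.
\end{equation}

\emph{Step 1: localisation.} Let $\rho=\delta^{\eta/4}$, $y=z-Z(t)$ and $D=\{r\leq\rho^2,\ |y|\leq\rho\}$, and define $w=(r/R)\mathbf 1_D$. We show that
\begin{equation}\label{loc}
\int w^2d\mu\leq1+O(\delta^+),\qquad\int_{D^c}r\,d\mu=O(\delta^+)R.
\end{equation}
Let $\zeta$ be smooth and concave, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. Let $\chi$ be smooth, even and non-increasing on $[0,\infty)$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put
\begin{equation}
\Psi_0=\rho^4\zeta(r^2/\rho^4),\qquad\Psi_1=(1-\chi(y/\rho))\Psi_0,\qquad P_i=\int\Psi_id\mu.
\end{equation}
Then $0\leq r\partial_r\Psi_i\leq2\Psi_i$. The fields $\Phi=r^{-1}\nabla^\perp\Psi_i$ satisfy $|\sigma_\Phi|+|\kappa_\Phi|\lesssim\rho^{-2}$. By (\ref{av}) and (\ref{ident}), the self-induced part of $P_i'$ is thus $\lesssim\gamma\rho^{-2}H=O(\delta^+)R^2$.

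The derivative of the cut-off contributes $-\rho^{-1}\int\Psi_0\chi'(y/\rho)(V_z-Z')d\mu$ to $P_1'$. The part with $r\leq\rho$ is non-positive by (\ref{linear}). For $r>\rho\geq|y|$ we have $|V_z-Z'|\lesssim r$ by (\ref{quot}), so the other part is $\lesssim\rho^2P$. With (\ref{strain}) we get
\begin{equation}
P_1'\leq2(S+o(1))P_1+O(\delta^+)R^2,\qquad P_1(0)=0,
\end{equation}
and hence $P_1=O(\delta^+)R^2$. Wherever $\partial_r\Psi_0\neq0$, either $|y|\leq\rho$ and $\sigma_V=S+O(\delta^+)$, or $\Psi_0=\Psi_1$. Thus
\begin{equation}
P_0'\leq2(S+O(\delta^+))P_0+O(\delta^+)R^2,\qquad P_0(0)\leq(\delta+a_0)^2,
\end{equation}
which gives the first part of (\ref{loc}). The second follows from $\int_{D^c}r\,d\mu\leq\rho^{-2}P+P_1^{1/2}$.

By (\ref{av}), (\ref{quot}) and (\ref{logs}), $G+|a_V|\lesssim(\underline r+\underline r^2)\lambda^2$. Pairs outside $D\times D$ therefore contribute only $O(\delta^+)R$ to $H$ and to $H'=A(V;\mu)$.

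\emph{Step 2: the energy deficit controls the core.} Let
\begin{equation}
\Delta=\log\frac Ra-\frac HR,\qquad\nu(x)=\mu(\{x':|x-x'|\leq b\}).
\end{equation}
By (\ref{H0}), $\Delta(0)=O(1)$. Write $w'=w(x')$. Since $F(s)\leq\frac12\log_+\frac1s+C$, on $D\times D$ we have
\begin{equation}
\frac GR\leq\frac{w+w'}2\Big(\log\frac Rb+\eta L\,\mathbf 1_{|x-x'|\leq b}+\log_+\frac a{|x-x'|}+C\Big)+ww'.
\end{equation}
By (\ref{density}), $\int\log_+(a/|x-x'|)d\mu(x')\lesssim(r+a)/R\lesssim w+1$ for $x\in D$. Integrating and using (\ref{loc}), we obtain
\begin{equation}
\frac HR\leq\log\frac Ra-\eta L\Big(1-\int w\nu\,d\mu\Big)+C.
\end{equation}
In particular $\Delta$ is bounded below. So there is a constant $C_0$ for which
\begin{equation}\label{defm}
m:=\frac{\Delta+C_0}{\eta L}\geq\frac1L,\qquad\int w\nu\,d\mu\geq1-m.
\end{equation}
From now on errors $O(\delta^+)$ can be absorbed in $O(m)$. We have
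\begin{equation}
\int\big((w-\nu)^2+1-\nu^2\big)d\mu=\int w^2d\mu-2\int w\nu\,d\mu+1\lesssim m,
\end{equation}
and therefore
\begin{equation}\label{var}
\int(1-\nu)d\mu+\int(w-1)^2d\mu\lesssim m.
\end{equation}
Let $\mathcal G$ be the set of pairs with $|x-x'|\leq b$ and $w,w'\in[\frac12,2]$. From (\ref{defm}), (\ref{var}) and the inequality $w\leq2(w-1)^2$ for $w\geq2$ we deduce
\begin{equation}\label{good}
(\mu\otimes\mu)(\mathcal G^c)\lesssim m,\qquad\iint_{\mathcal G}w\,d\mu d\mu\geq1-Cm.
\end{equation}

\emph{Step 3: evolution of the deficit.} By (\ref{av}) and (\ref{linear}), on $D\times D$
\begin{equation}
a_V=SG-3S\sqrt{rr'}sF'(s)(1-\cos2\beta)+O(\rho^{1/2}\underline r\lambda^2).
\end{equation}
The second term is non-negative, so we may discard it outside $\mathcal G$ to get a lower bound. On $\mathcal G$,
\begin{equation}\label{near}
-\sqrt{rr'}sF'(s)=\frac R2\big(w+O(\delta^+)\big).
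\end{equation}
Since $R'=SR$ and $(\log\frac Ra)'=\frac32S$, it follows that
\begin{equation}
\Delta'\leq\frac32S\Big(1-\iint_{\mathcal G}w(1-\cos2\beta)d\mu d\mu\Big)+O(\delta^+).
\end{equation}
With (\ref{good}) and (\ref{strain}) this becomes
\begin{equation}\label{deficit}
\Delta'\leq\frac3{10}\Theta+Cm+o(1),\qquad\text{where}\quad\Theta=\iint_{\mathcal G}w\cos2\beta\,d\mu d\mu.
\end{equation}

\emph{Step 4: the anisotropy $\Theta$ averages out.} Take $k\in C_c^\infty((\frac14,4))$ with $k(s)=\sqrt s$ on $[\frac13,3]$, and consider the symmetric function
\begin{equation}
\Psi(x,x')=(r-r')(z-z')\,\chi\Big(\frac{|x-x'|}{2b}\Big)k\Big(\frac rR\Big)k\Big(\frac{r'}R\Big).
\end{equation}
Let $Q=\iint\Psi\,d\mu d\mu$, so that $|Q|\lesssim b^2$. By (\ref{quot}), and since $\sigma_V$, $R'/R$ and $b'/b$ are bounded,
\begin{equation}
|(\partial_t+V(x)\cdot\nabla_x+V(x')\cdot\nabla_{x'})\Psi|\lesssim b^2\lambda.
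\end{equation}
Applying (\ref{ident}) in both variables, we find
\begin{equation}\label{virial}
Q'=O(b^2L)-\frac{\gamma}{2\pi}\iiint a_\Phi(x,x')\,d\mu(x)d\mu(x')d\mu(x''),\qquad\Phi=r^{-1}\nabla^\perp\Psi(\cdot,x'').
\end{equation}
The field $\Phi$ is supported in $\{R/4\leq r\leq4R\}$ and satisfies $|\nabla\Phi|\lesssim1/R$ and $|\sigma_\Phi|\lesssim b/R^2$. So (\ref{av}) and (\ref{kernel}) give $|a_\Phi|\lesssim1+\lambda b/R$ everywhere.

Now suppose that all three pairs formed from $x,x',x''$ lie in $\mathcal G$. By (\ref{good}), this excludes a set of triples of measure $O(m)$. On the disc of radius $b$ about $x''$ we have
\begin{equation}
\nabla\Phi=\frac1R\operatorname{diag}(-1,1)+O(b/R^2).
\end{equation}
Hence $\kappa_\Phi=-R^{-1}(\cos2\beta+O(\delta^+))$, and $a_\Phi=w\cos2\beta+O(\delta^+)\lambda$ by (\ref{near}). The triple integral in (\ref{virial}) is thus $\Theta+O(m)$. As $b^2/\gamma=O(\delta^+)$, integration in time yields
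\begin{equation}
\Big|\int_0^t\Theta\,ds\Big|\lesssim1+\int_0^tm\,ds.
\end{equation}

Inserting this into (\ref{deficit}) and recalling (\ref{defm}), we arrive at
\begin{equation}
m(t)\leq o(1)+\frac CL\int_0^tm\,ds\qquad\text{for }t\leq T_1\leq5L.
\end{equation}
By Gr\"onwall's inequality $m=o(1)$, and the lemma follows from (\ref{var}).
\end{proof}

\subsection*{Conclusion}
Let $t\in[T_1-1,T_1]$, so that $R\geq\delta^{3\eta}$ and $b\leq\delta^{\theta+\frac12-\frac52\eta}$. By Lemma \ref{core} and Stokes' theorem, the circulation of $u$ along any circle about $x_*$ with radius in $[b,2b]$ has absolute value at least $\gamma/2-CRb^2\geq\gamma/4$. The integral of $|u|\,drdz$ over the corresponding annulus is therefore at least $\gamma b/4$. If $\mathcal T\subset\Real^3$ is obtained by rotating this annulus about the axis, H\"older's inequality gives
\begin{equation}
\norm{u(t)}_{L^p(\mathcal T)}\gtrsim\gamma b^{\frac2p-1}R^{\frac1p}\geq\delta^{g-(\theta+\frac12)(1-\frac2p)+4\eta}=\delta^{-c}
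\end{equation}
with $c>0$. By Lemma \ref{ambient}, in the original variables these times lie in $I$ and $\mathcal T$ lies in $B$. Hence
\begin{equation}
\int_I\norm{u^\delta}_{L^p(B)}dt\gtrsim\Omega^{-1}U\ell^{3/p}\delta^{-c}\to\infty,
\end{equation}
because $\Omega$, $U$ and $\ell$ are comparable to powers of $L$. This proves Proposition \ref{inflation}, and with it Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{torus}}
Let $d=3$, and let $X$ be the space of solenoidal fields in $L^p(\Torus^3)$, continuous if $p=\infty$. Let $\mathcal N_n\subset X$ consist of the data which have an admissible solution with $\norm{v(t)}_p\leq n$ for almost every $t\in[0,1/n]$. By weak continuity, this bound then holds for every $t\in[0,1/n]$. It suffices to show that $\mathcal N_n$ is nowhere dense.

Fix a smooth $u_0\in X$ with local smooth solution $u$, and let $\varepsilon>0$. We apply Proposition \ref{inflation} to the zero background, in $X_p$ if $p<\infty$ and in $X^0$ if $p=\infty$. This gives a smooth solution $w$ on $\Real^3\times[0,1]$ with $\norm{w(0)}_p<\varepsilon$ and $\norm{w(s_0)}_p>1/\varepsilon$ for some $s_0\in(0,1)$.

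Let $x(t)$ be a particle trajectory of $u$, and put $U=\ell^{-3/p}\geq1$ for small $\ell$. We look for a solution on $\Torus^3$ of the form
\begin{equation}
\tilde u(x,t)=u(x,t)+U\tilde w(y,s),\qquad y=\frac{x-x(t)}{\ell},\quad s=\frac{Ut}{\ell}.
\end{equation}
This scaling preserves the $L^p$ norm. On the enlarged torus, $\tilde w$ has to solve
\begin{equation}\label{pert}
\partial_s\tilde w+(\bar u+\tilde w)\cdot\nabla\tilde w+\tilde w\cdot\nabla\bar u+\nabla\tilde{\mathsf p}=0,\qquad\operatorname{div}\tilde w=0,
\end{equation}
where $\bar u=(u-x'(t))/U$ vanishes at $y=0$ and all its space derivatives are $O(\ell)$.

Approximate $w$ in $C^1([0,1];H^4)$ by a smooth, solenoidal and compactly supported field $w_1$, and its pressure in $C([0,1];H^4)$ by a compactly supported function. If this approximation is chosen first and $\ell$ afterwards, then $w_1$ solves (\ref{pert}) up to an arbitrarily small error in $H^3$, while its $H^4$ norm stays bounded. The $H^3$ energy estimate for $\tilde w-w_1$ involves $\bar u$ only through its derivatives, and its constants do not depend on the size of the torus. Therefore the solution of (\ref{pert}) with $\tilde w(0)=w_1(0)$ is smooth on $[0,1]$ and arbitrarily close to $w_1$ in $H^3\subset L^p$.

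For small $\varepsilon$ and then small $\ell$ we thus get $\norm{\tilde u(0)-u_0}_p<\varepsilon$ and $\norm{\tilde u(t)}_p>n$ at the time $t=\ell s_0/U<1/n$. By (\ref{ws}) and the lower semicontinuity of the $L^p$ norm on $L^2$, a neighbourhood of $\tilde u(0)$ is disjoint from $\mathcal N_n$. So $\mathcal N_n$ is nowhere dense.

For $d>3$ we regard $X$ as a space of fields on $\Torus^d$ which depend on, and take values in, the first three coordinates. The same argument applies, since (\ref{ws}) holds for all admissible solutions on $\Torus^d$. \qed

\end{document}
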